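\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Prop]{Remark}
\newtheorem{ex}[Prop]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Coarse embeddings between connected Lie groups}
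\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a coarse embedding between two connected Lie groups cannot decrease the rank or the dimension of the exponential radical, both computed in a solvable model. Moreover it induces a linear map under which every nonzero weight of the source is a positive multiple of the pullback of a weight of the target. The same holds for regular maps, and after multiplying the target by any space of subexponential growth. As consequences we show that the Hirsch length of $\Gamma/\Fit(\Gamma)$ is monotone under coarse embeddings of polycyclic groups, we determine the products of free groups that coarsely embed in a real algebraic group, and we decide when there is a regular map between two groups $\mathcal O_K\rtimes\mathcal O_K^\times$ of exponential growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
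Coarse embeddings are the geometric counterpart of inclusions of closed subgroups. The regular maps of Benjamini, Schramm and Tim\'ar \cite{BST} are slightly more general. Maps of either kind may compress distances by an arbitrary amount, so they do not induce embeddings of asymptotic cones, and most quasi-isometry invariants say nothing about them. A basic problem is to find which algebraic invariants of a connected Lie group, or of a polycyclic group, remain monotone when subgroups are replaced by coarse embeddings.

Few such invariants are known in general. Besides growth there is the asymptotic dimension, which is the codimension of a maximal compact subgroup \cite{CG}. For polycyclic groups it is the Hirsch length; see also \cite{Shalom, Sauer}. Hume, Mackay and Tessera \cite{HMT} computed the Poincar\'e profiles of connected unimodular Lie groups. These give strong obstructions in rank one, but they take the same value on all polycyclic groups of exponential growth and all symmetric spaces of higher rank. Hume \cite{Hume} found further obstructions when the source is a horocyclic product of trees. For quasi-isometries much more is known, from the work of Eskin, Fisher and Whyte \cite{EFW} and Peng \cite{Peng} to the recent preprint \cite{OpenAI}.

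In nonpositive curvature two more invariants are available. Bensaid \cite{Bensaid} proved that the rank of a symmetric space of noncompact type is monotone under coarse embeddings, and answered a question of Fisher and Whyte \cite{FW} on this subject. Buyalo and Schroeder \cite{BS} proved Gromov's conjecture that the dimension minus the rank bounds the dimension of the boundary of a quasi-isometrically embedded hyperbolic space. Related to the rank is the largest $n$ for which a product $F_2^n$ of free groups embeds coarsely, a number studied in \cite{BN} and by Hagen and Sisto \cite{HS}. Bensaid's proof rests on filling inequalities in the target, and these fail in solvable groups, where fillings can be exponentially large. For instance, as far as we know it was open whether $F_2\times F_2$ coarsely embeds in some group $\ZZ^m\rtimes\ZZ$.

In this paper we prove the monotonicity of both invariants for all connected Lie groups. Such a group $G$ is quasi-isometric to a simply connected solvable one, whose \emph{weights} are the real parts of the roots of its adjoint representation. Let $r(G)$ be the dimension of the span of the weights, and let $e(G)$ be the dimension of the exponential radical of this solvable model. For a symmetric space $X$ of noncompact type they are $\rank X$ and $\dim X-\rank X$. Theorem \ref{Main} says that if there is a regular map $G\to H\times Y$, where $Y$ has subexponential growth, then
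$$r(G)\le r(H)\qquad\text{and}\qquad e(G)\le e(H).$$
It also gives a single linear map under which each nonzero weight of $G$ is a positive multiple of the pullback of a weight of $H$. No assumption is made on unimodularity, on the structure of the nilradicals or on the dimensions.

It follows that $F_2^n$ coarsely embeds in a real algebraic group $H$ exactly when $n\le r(H)$. For a polycyclic group $\Gamma$ the number $r$ is the Hirsch length of the quotient by the Fitting subgroup, so this Hirsch length is monotone, and $F_2\times F_2$ embeds in no $\ZZ^m\rtimes\ZZ$. For the groups $\mathcal O_K\rtimes\mathcal O_K^\times$ of number fields the two inequalities are also sufficient for the existence of a regular map. We do not obtain a classification of coarse embeddings in general, since we do not compare the multiplicities of individual weights. However, for diagonal groups $\RR^e\rtimes\RR^k$ each of the two parts of the theorem is exact when taken alone (Proposition \ref{Sharp}).

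The inequality for $e$ adapts the idea of Buyalo and Schroeder \cite{BS} of mapping the target to a space of small dimension with fibers of small growth. We combine it with the splitting of a solvable group into a logarithmically distorted radical and a quotient of polynomial growth, which was used to compute dimensions by Cornulier \cite{Cor} and by Higes and Peng \cite{HP}. The linear map is the drift of a cocycle over a space of translates of the embedding. The use of invariant measures on such spaces goes back to Shalom \cite{Shalom} and Sauer \cite{Sauer}, and here it plays the role that coarse differentiation plays in \cite{EFW, Peng}. The main step is a shadowing estimate that uses several directions at once.

Section \ref{Weights} contains the definitions and some facts on solvable groups. In Section \ref{Radical} we prove the inequality for the exponential radical. Section \ref{Shadow} is devoted to the shadowing estimate, and in Section \ref{Drift} we construct the linear map. The main theorem is proved in Section \ref{Lie} and applied to polycyclic groups in Section \ref{Poly}.

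\section{Regular maps and weights of solvable Lie groups}\label{Weights}
Our spaces are connected graphs of bounded degree, compactly generated second countable locally compact groups, and products of these. A group carries the word metric of a compact symmetric generating neighborhood of the identity, and $|g|=d(1,g)$. We write $\size(Z)$ for the least number of closed unit balls that cover a set $Z$. Balls of a given radius have uniformly bounded size. The letter $C$ denotes constants that may change from line to line.

\begin{Def}
A map $f$ is \emph{regular} if there is $C$ such that
$$d(f(x),f(x'))\le C\,d(x,x')+C\qquad\text{and}\qquad \size(f^{-1}(Z))\le C\size(Z)$$
for all points $x,x'$ and all sets $Z$. A space $Y$ has \emph{subexponential growth} if $v_Y(R)=\sup_y\size B(y,R)$ satisfies $\log v_Y(R)=o(R)$.
\end{Def}

Coarse embeddings are regular. In particular so are quasi-isometries and inclusions of closed compactly generated subgroups. Regularity is preserved under composition and under moving a map by a bounded amount. Throughout, $Y$ is a space of subexponential growth, possibly a point.

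Let $G$ be a simply connected solvable Lie group with Lie algebra $\fg$, and put $A_G=G/[G,G]=\fg/[\fg,\fg]$. By Lie's theorem $\ad\fg$ is triangular in some basis of $\fg\otimes\CC$. The diagonal entries are complex valued linear forms on $A_G$, the \emph{roots}.

\begin{Def}
The \emph{weights} of $G$ are the real parts of its roots. The \emph{rank} $r(G)$ is the dimension of their span.
\end{Def}

Fix a Cartan subalgebra $\fp$. It is nilpotent and it maps onto $A_G$. Grouping its generalized eigenspaces by real parts gives a grading $\fg=\bigoplus\fg_\alpha$ by the weights, with $\fg_\alpha\subset[\fg,\fg]$ for $\alpha\ne0$.

\begin{Def}
Let $\fe$ be the subalgebra generated by the $\fg_\alpha$ with $\alpha\neq0$. It is a nilpotent ideal, and the closed subgroup $\Exp(G)=\exp\fe$ is the \emph{exponential radical}. We put $e(G)=\dim\fe$.
\end{Def}

\begin{Prop}[Guivarc'h \cite{Guiv}, Osin \cite{Osin}]\label{Distortion}
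There is $C$ such that $|\exp X|\le C\log(2+\|X\|)$ in $G$ for every $X\in\fe$.
\end{Prop}

In the target it is convenient to use the classical semisimple splitting.

\begin{Lem}\label{Split}
Let $H$ be a simply connected solvable Lie group and $A=A_H$. Then $H$ is a closed subgroup of a group $L=U\rtimes A$, where $U$ is simply connected nilpotent, and the action of $A$ on $\fu\otimes\CC$ is diagonalizable with characters $e^{\chi}$, for $\chi$ a root of $H$. The weight spaces $\fu_\beta$ with $\beta\neq0$ generate an ideal of dimension $e(H)$.
\end{Lem}
\begin{proof}
For $a\in A$ let $s(a)$ act by the scalar $\chi(a)$ on the generalized eigenspace of a Cartan subalgebra $\fp$ with root $\chi$. The $s(a)$ are commuting real derivations of $\fh$ with image in $[\fh,\fh]$. Use them to form $L=H\rtimes A$. Let $\bar X\in A$ be the image of $X\in\fh$, and put $\fu=\{X-\bar X: X\in\fh\}$. This is a complement of $A$, and it is an ideal because it contains the derived algebra $[\fh,\fh]$ of $\fh\rtimes A$.

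The element $X-\bar X$ is $\ad$-nilpotent when $X\in\fp$ and when $X\in[\fh,\fh]$. In a solvable algebra such elements form a subspace, so $\fu$ is nilpotent. Finally $X\mapsto X-\bar X$ is an isomorphism of $A$-modules which is the identity on $[\fh,\fh]$. This gives the remaining claims.
\end{proof}

For the rest of the paper $L$ is the group of Lemma \ref{Split} and $h:L\to A$ is the projection, which we call the \emph{height}. We fix a basis $X_1,\dots,X_m$ of $\fu\otimes\CC$ such that $\Ad(a)X_j=e^{\chi_j(a)}X_j$ and $[\fu,X_j]$ lies in the span of the $X_i$ with $i>j$. For $y\in U$ let $y_j$ be the coordinates of $\log y$, and put $\|y\|=\max|y_j|$. By the Baker--Campbell--Hausdorff formula there are polynomials $P_j$ with
\begin{equation}\label{BCH}
(yy')_j=y_j+y'_j+P_j(y_1,\dots,y_{j-1},y'_1,\dots,y'_{j-1}).
\end{equation}

\begin{Lem}\label{Sizes}
There is $C$ with the following properties.
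\begin{enumerate}
\item For $D\ge1$ the set $\{ya:\ \|y\|\le e^D,\ \|a\|\le D\}\subset L$ has size at most $e^{CD}$.
\item There is a continuous map $\nu:L\to\RR^{e(H)}$ such that $\nu^{-1}(z)\cap B(1,R)$ has size at most $CR^C$ for all $z$ and all $R\ge1$.
\end{enumerate}
\end{Lem}
\begin{proof}
For $\rho\ge2$ the set $\{y\in U:\|y\|\le\rho\}$ has size at most $\rho^C$. Indeed, by \eqref{BCH}, two of its points whose coordinates differ by a large enough negative power of $\rho$ are at distance at most $1$. Write each $a\in A$ as $a_0a_1$, with $a_0$ in a fixed lattice and $a_1$ bounded. Then
\begin{equation}\label{Conj}
ya=a_0\,(a_0^{-1}ya_0)\,a_1 .
\end{equation}
In (1) there are at most $CD^C$ choices of $a_0$, and $\|a_0^{-1}ya_0\|\le e^{CD}$. This proves (1).

For (2), let $E\subset U$ be the subgroup corresponding to the ideal of Lemma \ref{Split}, and let $\mathfrak v\subset\fu_0$ be a linear complement of that ideal. Every $g\in L$ is uniquely of the form $n\exp(v)a$ with $n\in E$, $v\in\mathfrak v$ and $a\in A$, and the factors depend continuously on $g$. Put $\nu(g)=\log n$.

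The group $A$ acts by uniformly bounded operators on $\fu_0$, hence also on the Lie algebra of $U/E$. If $|g|\le R$, then $\|a\|\le CR$, and the image of $\exp v$ in $U/E$ is a product of at most $R$ elements of a fixed compact set. Thus $\|v\|\le CR^C$. Conjugation by $a_0$ preserves this bound up to a constant. By \eqref{Conj} the possible elements $\exp(v)a$ form a set of size at most $CR^C$, and $\nu^{-1}(z)\cap B(1,R)$ lies in a left translate of that set.
\end{proof}

\section{Dimension of the exponential radical}\label{Radical}
We need the following well known form of the Lebesgue covering theorem.

\begin{Lem}\label{Lebesgue}
If $k<e$ and $\psi:[0,1]^e\to\RR^k$ is continuous, then some connected component of a fiber of $\psi$ meets two opposite faces of the cube.
\end{Lem}
\begin{proof}
Call a set small if it does not meet two opposite faces, and suppose that all components of fibers are small. In a compact Hausdorff space a component is the intersection of its clopen neighborhoods. Hence each fiber is a finite disjoint union of small compact sets, and so it lies in a finite disjoint union of small open sets. The latter union contains the preimage of a neighborhood of the value.

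Refine these neighborhoods to a finite open cover of the image of multiplicity at most $k+1$. Pulling it back and splitting the preimages, we cover the cube by small open sets with multiplicity at most $k+1\le e$. This contradicts the Lebesgue covering theorem.
\end{proof}

\begin{Prop}\label{ExpMonotone}
Let $G$ and $H$ be simply connected solvable Lie groups. If there is a regular map $G\to H\times Y$, then $e(G)\le e(H)$.
\end{Prop}
\begin{proof}
By Lemma \ref{Split} there is a regular map $f=(f_1,f_2):G\to L\times Y$. Suppose that $e=e(G)>e(H)$.

Use real exponential coordinates $x_1,\dots,x_e$ on $\Exp(G)$, adapted to its lower central series. They satisfy a formula like \eqref{BCH}, with polynomials of degree at most some $s\ge1$. For large $\rho$ put $\rho_j=\rho^{(s+1)^j}$, $0\le j\le e$, and consider the box
$$Q=\{x\in\Exp(G):\ 0\le x_j\le\rho_j \text{ for } 1\le j\le e\}.$$
All constants below are independent of $\rho$. By Proposition \ref{Distortion}, $Q\subset B(1,C\log\rho)$.

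If $x,x'\in Q$ lie in one unit ball of $G$, then $x^{-1}x'$ lies in a fixed compact subset of $\Exp(G)$. Therefore
$$|x_j-x'_j|\le C\rho_{j-1}^s=C\rho_j/\rho_{j-1}\le C\rho_j/\rho .$$
On a connected set $K\subset Q$ that meets two opposite faces, some $x_j$ takes every value in $[0,\rho_j]$. Hence such a set satisfies
\begin{equation}\label{Long}
\size(K)\ge\rho/C .
\end{equation}

There is a continuous map $\varphi:Q\to L$ at distance at most $C$ from $f_1$. To see this, triangulate $Q$ so that each simplex lies in a unit ball, put $\varphi=f_1$ on the vertices, and extend over the skeleta. The extensions can be chosen uniformly bounded because $L$ is contractible and homogeneous, so each ball contracts in a concentric ball whose radius depends only on its own.

Lemma \ref{Lebesgue}, applied to $\nu\circ\varphi$, gives a connected set $K$ that meets two opposite faces and has $\varphi(K)\subset\nu^{-1}(z)\cap B(1,C\log\rho)$ for some $z$. By Lemma \ref{Sizes}(2) and regularity,
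$$\size(K)\le C\size(f(K))\le C(\log\rho)^C\,v_Y(C\log\rho)=\rho^{o(1)} .$$
For large $\rho$ this contradicts \eqref{Long}.
\end{proof}

\section{Shadowing in several directions}\label{Shadow}
Consider two paths in $L$ that end near each other and whose heights follow the same straight segment. Their starting points can differ greatly only in the coordinates whose weights increase along that segment. The next lemma applies this to several segments at once. When $U$ is not abelian the coordinates interact, so the induction has to treat all the segments together.

\begin{Lem}\label{Shadowing}
For every compact set $\Sigma\subset L$ there is $C$ with the following property. Let $(v_a)_{a\in F}$ be a nonempty finite family in $A$ such that no weight of $H$ is positive on all the $v_a$. Let $p,p'\in L$, $h_0\in A$, $n\ge1$ and $D\ge\log(n+2)$. Suppose that for each $a\in F$ there are sequences $p_a(t)$ and $p'_a(t)$ in $L$, $0\le t\le n$, such that:
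\begin{enumerate}
\item $p_a(0)=p$, $p'_a(0)=p'$ and $p_a(n)^{-1}p'_a(n)\in\Sigma$;
\item the steps $p_a(t)^{-1}p_a(t+1)$ and $p'_a(t)^{-1}p'_a(t+1)$ lie in $\Sigma$;
\item $h(p_a(t))$ and $h(p'_a(t))$ are within distance $D$ of $h_0+tv_a$.
\end{enumerate}
Then $p^{-1}p'=y\delta$ with $y\in U$, $\|y\|\le e^{CD}$, and $\delta\in A$, $\|\delta\|\le2D$.
\end{Lem}
\begin{proof}
Write $p_a(t)^{-1}p'_a(t)=y^a(t)\,\delta^a(t)$ with $y^a(t)\in U$ and $\delta^a(t)\in A$. By (3), $\|\delta^a(t)\|\le2D$. Let $w\tau$ and $w'\tau'$ be the two steps at time $t$, with $w,w'\in U$ and $\tau,\tau'\in A$. Then
\begin{equation}\label{Step}
y^a(t+1)=\tau^{-1}\bigl(w^{-1}\,y^a(t)\,w''\bigr)\tau,\qquad w''=\delta^a(t)\,w'\,\delta^a(t)^{-1}.
\end{equation}
Here $\|w\|\le C$ and $\|w''\|\le e^{CD}$.

We prove by induction on $j$ that $|y^a_j(t)|\le e^{CD}$ for all $a$ and $t$. Assume it for the indices smaller than $j$. By \eqref{BCH} and \eqref{Step},
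$$\bigl|e^{\chi_j(\tau)}y^a_j(t+1)-y^a_j(t)\bigr|\le e^{CD}.$$
Let $\beta$ be the real part of $\chi_j$, and put
$$\zeta^a(t)=e^{\chi_j(h(p_a(t))-h_0)}\,y^a_j(t).$$
By (3) the modulus of the exponential factor lies between $e^{t\beta(v_a)-CD}$ and $e^{t\beta(v_a)+CD}$. As $h(p_a(t+1))=h(p_a(t))+\tau$, we get
\begin{equation}\label{Increment}
|\zeta^a(t+1)-\zeta^a(t)|\le e^{t\beta(v_a)+CD}.
\end{equation}

Suppose first that $\beta(v_a)\le0$. By (1), $|\zeta^a(n)|\le e^{n\beta(v_a)+CD}$. Summing \eqref{Increment} between $t$ and $n$ gives $|\zeta^a(t)|\le(n+1)e^{t\beta(v_a)+CD}$. Since $n+1\le e^D$, this proves the bound on $y_j^a(t)$.

By hypothesis at least one $a$ satisfies $\beta(v_a)\le0$, and $y^a(0)$ does not depend on $a$. So $|\zeta^a(0)|\le e^{CD}$ for every $a$. If now $\beta(v_a)>0$, summing \eqref{Increment} between $0$ and $t$ gives again $|\zeta^a(t)|\le(n+1)e^{t\beta(v_a)+CD}$.

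This completes the induction. The constants depend only on $L$ and $\Sigma$, and the lemma is the case $t=0$.
\end{proof}

\section{Drift of a regular map}\label{Drift}
In this section the source is any amenable group $S$ in our class. This lets us treat Lie groups and products of trees together. Let $\Gamma\subset S$ be a finitely generated nilpotent subgroup, not necessarily discrete.

\begin{Def}\label{Contracting}
A nonzero homomorphism $\alpha:\Gamma\to\RR$ is \emph{contracting} if there are sets $Z_n\subset S$ of cardinality $2^n$ such that:
\begin{enumerate}
\item the number of points of $Z_n$ in a unit ball is uniformly bounded;
\item for each $a\in\Gamma$ with $\alpha(a)>0$ there is an integer $k\ge1$ such that the set $\{a^{-t}ua^t:\ n\ge1,\ u\in Z_n,\ t\ge kn\}$ is bounded.
\end{enumerate}
\end{Def}

\begin{ex}\label{LieExample}
Let $S=G$ be simply connected solvable. Choose elements of a Cartan subalgebra that project to a basis of $A_G$, and let $\Gamma$ be generated by their exponentials. It is nilpotent. A homomorphism from $\Gamma$ to a vector space is determined by its values on the generators, so it comes from a unique linear map on $A_G$.

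Every nonzero weight $\alpha$ is contracting. Indeed, take $0\ne X\in\fg_\alpha$ and $Z_n=\{\exp(jX):1\le j\le2^n\}$. Condition (1) holds because $\exp(\RR X)$ is a closed copy of $\RR$. The eigenvalues of $\Ad(a)$ on $\fg_\alpha$ have modulus $e^{\alpha(a)}$. So $\|\Ad(a^{-t})X\|\le Ce^{-t\alpha(a)/2}$ when $\alpha(a)>0$, which gives (2).
\end{ex}

\begin{ex}\label{TreeExample}
Let $S=(\QQ_2\rtimes\ZZ)^d$, where in each factor the generator $a$ of $\ZZ$ satisfies $a^{-1}ua=2u$. This amenable group acts properly and cocompactly on a product of $d$ trivalent trees, so it is quasi-isometric to $F_2^d$. The $d$ coordinates of $\Gamma=\ZZ^d$ are contracting, with $Z_n=\{j2^{-n}:1\le j\le2^n\}$ in the corresponding factor.
\end{ex}

The following lemma is due to Guichardet \cite{Gui}; see also \cite{Shalom}. We recall the short proof.

\begin{Lem}\label{Guichardet}
Let $\pi$ be an orthogonal representation of $\Gamma$ without nonzero invariant vectors. Every cocycle for $\pi$ is a pointwise limit of coboundaries.
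\end{Lem}
\begin{proof}
Let $s$ run over a finite symmetric generating family. The cocycles form a Hilbert space with $\|b\|^2=\sum\|b(s)\|^2$, and $b$ is orthogonal to the coboundaries exactly when $\sum b(s)=0$. We show that such a $b$ vanishes.

For central $z$ we have $(\pi(g)-1)b(z)=(\pi(z)-1)b(g)$. Summing over the generators shows that $b(z)$ is invariant, hence zero. Then $b$ takes values in the vectors fixed by the center, and it descends to the quotient of $\Gamma$ by its center. We conclude by induction on the nilpotency class.
\end{proof}

\begin{Thm}\label{DriftThm}
Let $H$ be a simply connected solvable Lie group, and suppose that there is a regular map $S\to H\times Y$. Let $\alpha_1,\dots,\alpha_d:\Gamma\to\RR$ be contracting. Then there are a homomorphism $\lambda:\Gamma\to A_H$, weights $\beta_i$ of $H$ and numbers $c_i>0$ such that $\beta_i\circ\lambda=c_i\alpha_i$ for all $i$.
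\end{Thm}
\begin{proof}
Let $f=(f_1,f_2):S\to L\times Y$ be regular. After a bounded change it is Borel. Put $\theta=h\circ f_1:S\to A$.

\smallskip
\emph{Step 1: an invariant measure.}
Let $\phi\ge0$ be a continuous function on $S$ with compact support and integral $1$ for a left Haar measure, and put $\tilde\theta(g)=\int\theta(gx)\phi(x)\,dx$. This is at bounded distance from $\theta$. Also
$$\tilde\theta(gy)-\tilde\theta(g)=\int\bigl(\theta(gx)-\theta(g)\bigr)\bigl(\phi(y^{-1}x)-\phi(x)\bigr)\,dx$$
tends to $0$ as $y\to1$, uniformly in $g$. Let $\Omega$ be the closure, for uniform convergence on compact sets, of the functions $x\mapsto\tilde\theta(gx)-\tilde\theta(g)$ with $g\in S$. It is compact by the Arzel\`a--Ascoli theorem, and its elements satisfy
\begin{equation}\label{Lip}
\|\omega(x)-\omega(x')\|\le C\,d(x,x')+C .
\end{equation}
The formula $(\omega g)(x)=\omega(gx)-\omega(g)$ defines a continuous right action of $S$ on $\Omega$. As $S$ is amenable, it preserves a probability measure $\mu$.

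\smallskip
\emph{Step 2: the drift is a homomorphism.}
For $a\in\Gamma$ let $b(a)\in L^2(\Omega,\mu;A)$ be the function $\omega\mapsto\omega(a)$. Then $b$ is a cocycle, and $\omega(a^t)=\sum_{0\le i<t}b(a)(\omega a^i)$. By the ergodic theorem the limit
$$\lambda_\omega(a)=\lim_{t\to\infty}\omega(a^t)/t$$
exists almost everywhere, and it is the orthogonal projection of $b(a)$ to the $a$-invariant functions.

Write $b=b'+b''$, where $b'$ takes values in the $\Gamma$-invariant functions and $b''$ in their orthogonal complement. The projection to the $a$-invariant functions kills the value at $a$ of every coboundary. By Lemma \ref{Guichardet} it kills $b''(a)$. Hence $\lambda_\omega(a)=b'(a)(\omega)$. Since $b'$ is a homomorphism, so is $\lambda_\omega$ for almost every $\omega$.

\smallskip
\emph{Step 3: finitely many directions.}
Let $\alpha$ be contracting and let $F\subset\Gamma$ be a nonempty finite set on which $\alpha>0$. We claim that for almost every $\omega$ some weight of $H$ is positive on all of $\lambda_\omega(F)$.

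Replacing the elements of $F$ by positive powers, we may assume that $k=1$ in Definition \ref{Contracting} for each of them. Then
\begin{equation}\label{Merge}
d(ua^t,a^t)\le C\quad\text{and}\quad |u|\le Cn\qquad(a\in F,\ u\in Z_n,\ t\ge n).
\end{equation}
Suppose that the claim fails on a set $B$ of positive measure. Fix $\varepsilon>0$. Let $\Omega_n$ be the set of $\omega$ for which the limits $\lambda_\omega(a)$ exist and
$$\|\omega(a^t)-t\lambda_\omega(a)\|\le\varepsilon n\qquad(a\in F,\ 0\le t\le n).$$
Then $\mu(\Omega_n)\to1$. By invariance and Markov's inequality, the $\omega$ with $\omega u\notin\Omega_n$ for more than half of the $u\in Z_n$ form a set of measure at most $2(1-\mu(\Omega_n))$. So for all large $n$ there are $\omega\in B\cap\Omega_n$ and a set $Z\subset Z_n$ with at least $2^{n-1}$ elements such that $\omega u\in\Omega_n$ for all $u\in Z$.

Put $v_a=\lambda_\omega(a)$, and let $u\in Z$. We have $\omega(ua^t)=\omega(u)+(\omega u)(a^t)$. By \eqref{Lip} and \eqref{Merge} the left side is within $C$ of $\omega(a^t)$ for $t\ge n$. Letting $t\to\infty$ gives $\lambda_{\omega u}(a)=v_a$, and then $t=n$ gives $\|\omega(u)\|\le2\varepsilon n+C$. Consequently
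$$\|\omega(ua^t)-tv_a\|\le3\varepsilon n+C\qquad(u\in Z\cup\{1\},\ a\in F,\ 0\le t\le n).$$
This involves finitely many values of $\omega$. By the definition of $\Omega$, if $n$ is large there is $g\in S$ with
$$\|\theta(gua^t)-\theta(g)-tv_a\|\le4\varepsilon n$$
for the same $u$, $a$ and $t$.

For $u\in Z$ we apply Lemma \ref{Shadowing} to
$$p_a(t)=f_1(ga^t),\qquad p'_a(t)=f_1(gua^t),\qquad h_0=\theta(g),\qquad D=4\varepsilon n .$$
The hypothesis on the $v_a$ holds because $\omega\in B$. By \eqref{Merge} the set $\Sigma$ can be chosen independently of $n$ and $\varepsilon$. The lemma and Lemma \ref{Sizes}(1) show that $f_1(gZ)$ has size at most $e^{C\varepsilon n}$. Also $f_2(gZ)$ lies in a ball of radius $Cn$. By regularity and Definition \ref{Contracting}(1),
$$2^{n-1}\le C\size(gZ)\le Ce^{C\varepsilon n}\,v_Y(Cn),$$
with $C$ independent of $n$ and $\varepsilon$. For small $\varepsilon$ and large $n$ this is false, and the claim follows.

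\smallskip
\emph{Step 4: conclusion.}
The group $\Gamma$ has countably many finite subsets. So there is $\omega$ such that $\lambda=\lambda_\omega$ is a homomorphism and the claim holds for every $\alpha_i$ and every $F$. Since $H$ has finitely many weights, for each $i$ there is one weight $\beta_i$ such that $\beta_i\circ\lambda$ is positive on the whole set $\{a\in\Gamma:\alpha_i(a)>0\}$.

Regard $\alpha_i$ and $\beta_i\circ\lambda$ as linear forms on $(\Gamma/[\Gamma,\Gamma])\otimes\RR$. Rational directions are dense, so the nonzero form $\beta_i\circ\lambda$ is nonnegative on the half-space $\alpha_i>0$. Hence it is a positive multiple of $\alpha_i$.
\end{proof}

\section{Coarse embeddings of connected Lie groups}\label{Lie}
We pass from solvable groups to all connected Lie groups by the following result. A solvable Lie group is \emph{triangulable} if it is simply connected and all its roots are real.

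\begin{Prop}[Cornulier {\cite[Section 6]{Cor}}]
Every connected Lie group is quasi-isometric to a triangulable Lie group.
\end{Prop}

\begin{Def}
A \emph{model} of a space $G$ is a simply connected solvable Lie group quasi-isometric to $G$. The space $A_G$, the weights of $G$ and the numbers $e(G)$ and $r(G)$ are those of a chosen model.
\end{Def}

For a symmetric space of noncompact type, the solvable part of the Iwasawa decomposition is a model, and its nonzero weights are the positive restricted roots. We can now prove the main result.

\begin{Thm}\label{Main}
Let $G$ and $H$ be connected Lie groups and let $Y$ have subexponential growth. Suppose that there is a regular map, for instance a coarse embedding, $G\to H\times Y$. Then, for any choice of models:
\begin{enumerate}
\item $e(G)\le e(H)$;
\item there is a linear map $\lambda:A_G\to A_H$ such that every nonzero weight of $G$ is a positive multiple of $\beta\circ\lambda$ for some weight $\beta$ of $H$.
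\end{enumerate}
In particular $r(G)\le r(H)$, and the nonzero weights of $H$ lie on at least as many rays as those of $G$.
\end{Thm}
\begin{proof}
Composing with quasi-isometries, we may assume that $G$ and $H$ are their own models. Then (1) is Proposition \ref{ExpMonotone}, and (2) is Theorem \ref{DriftThm} applied to Example \ref{LieExample}.

By (2) the span of the weights of $G$ is contained in the image under $\lambda^*$ of the span of the weights of $H$. Likewise each ray of weights of $G$ is the image of a ray of weights of $H$. This gives the last assertion.
\end{proof}

\begin{Rem}
It follows that $e(G)$ and $r(G)$ do not depend on the model. By \cite{CG} and \cite{Cor}, $e(G)$ is the asymptotic dimension of $G$ minus the dimension of its asymptotic cones. The dimension of the cones is not itself monotone, as a horosphere in hyperbolic $3$-space shows.
\end{Rem}

Given nonzero linear forms $\alpha_1,\dots,\alpha_e$ on a vector space $V$, the \emph{diagonal group} with these weights is $\RR^e\rtimes V$, where $v$ multiplies the $i$-th coordinate by $e^{\alpha_i(v)}$. A family of pairs $(x,v)$, $(x',v')$ in it is at bounded distance exactly when the numbers
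\begin{equation}\label{Bounded}
\|v-v'\|\qquad\text{and}\qquad e^{-\alpha_i(v)}|x_i-x'_i|
\end{equation}
are bounded. For these groups each part of Theorem \ref{Main} has a converse.

\begin{Prop}\label{Sharp}
Let $G=\RR^e\rtimes V$ be a diagonal group with weights $\alpha_i$.
\begin{enumerate}
\item $G$ coarsely embeds in $(\mathbb H^2)^k\times\RR^N$ for some $N$ if and only if $k\ge e$.
\item Let $\mathcal B$ be a finite set of nonzero linear forms on a vector space $W$. Then $G$ coarsely embeds in $H\times\RR^N$, for some $N$ and some diagonal group $H=\RR^m\rtimes W$ with weights in $\mathcal B$, if and only if there is a linear map $\lambda:V\to W$ such that each $\alpha_i$ is a positive multiple of $\beta_i\circ\lambda$ for some $\beta_i\in\mathcal B$.
\end{enumerate}
\end{Prop}
\begin{proof}
The conditions are necessary by Theorem \ref{Main}. For the converse in (1), note that $G$ is a closed subgroup of $(\RR\rtimes\RR)^e\times V$, and that $\RR\rtimes\RR$ is a model of $\mathbb H^2$.

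In (2), rescale $\lambda$ so that $\beta_i\circ\lambda=c_i\alpha_i$ with $0<c_i<1$. By Assouad's theorem \cite{Assouad} there are maps $\varphi_i:\RR\to\RR^{m_i}$ such that $\|\varphi_i(x)-\varphi_i(x')\|$ is comparable to $|x-x'|^{c_i}$. Let $H=(\bigoplus\RR^{m_i})\rtimes W$, with weight $\beta_i$ on $\RR^{m_i}$. By \eqref{Bounded}, the map
$$(x,v)\mapsto\bigl(((\varphi_i(x_i))_i,\lambda(v)),\,v\bigr)\in H\times V$$
is a coarse embedding.
\end{proof}

We turn to products of free groups. For symmetric spaces the existence statement below is contained in \cite{BN}; see also \cite{FW}.

\begin{Cor}\label{Trees}
Let $H$ be a connected Lie group. If there is a regular map $F_2^n\to H\times Y$, then $n\le r(H)$.

Conversely, suppose that the Lie algebra of a triangulable model of $H$ has an abelian subalgebra $\mathfrak b$ on which the restrictions of the weights span a space of dimension $r(H)$. Then $F_2^{r(H)}$ coarsely embeds in $H$. This applies to the identity component of every real linear algebraic group.
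\end{Cor}
\begin{proof}
The first claim follows from Theorem \ref{DriftThm} and Example \ref{TreeExample}, as the $n$ coordinates are linearly independent.

For the converse, put $r=r(H)$. Let $\fn$ be the nilradical of the Lie algebra of the model, and let $\mathfrak i$ be maximal among the abelian ideals of $\fn$ that are invariant under $\mathfrak b$. Then $\mathfrak i$ equals its centralizer $\mathfrak z$ in $\fn$. Otherwise $\fn+\mathfrak b$ would have a common real eigenvector in $\mathfrak z/\mathfrak i$, and we could enlarge $\mathfrak i$ by it.

Suppose that $X\in\mathfrak b$ acts nilpotently on $\mathfrak i$. The semisimple part $\sigma$ of $\ad X|_{\fn}$ is then a derivation that vanishes on $\mathfrak i$. So $[\sigma\fn,\mathfrak i]=0$, whence $\sigma\fn\subset\mathfrak i$, $\sigma^2=0$ and $\sigma=0$. Thus all the weights vanish at $X$. It follows that the weights of $\mathfrak b$ on $\mathfrak i$ span a space of dimension $r$.

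Since $\mathfrak b$ is abelian, each of these weights has an eigenvector. Choose $r$ eigenvectors in $\mathfrak i$ with independent weights, and $r$ elements of $\mathfrak b$ dual to these weights. They span the Lie algebra of a closed subgroup $(\RR\rtimes\RR)^r$ of the model. This subgroup is quasi-isometric to $(\mathbb H^2)^r$, which contains $F_2^r$ coarsely.

Finally, the identity component of a real linear algebraic group has a closed cocompact subgroup which is the semidirect product of a unipotent group and the identity component of a split torus. We take for $\mathfrak b$ the Lie algebra of the torus.
\end{proof}

\section{Coarse embeddings of polycyclic groups}\label{Poly}
A polycyclic group has a subgroup of finite index that is a cocompact lattice in a simply connected solvable Lie group \cite[Chapter IV]{Rag}. That Lie group is a model, so Theorem \ref{Main} applies. We write $\Fit(\Gamma)$ for the largest nilpotent normal subgroup of $\Gamma$.

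\begin{Lem}\label{Fitting}
For a polycyclic group $\Gamma$, the number $r(\Gamma)$ is the Hirsch length of $\Gamma/\Fit(\Gamma)$.
\end{Lem}
\begin{proof}
Neither number changes in a subgroup of finite index, so let $\Gamma$ be a lattice in its model $G$. Let $N$ be the nilradical of $G$. By Mostow's theorem $\Gamma\cap N$ is a lattice in $N$, and $\log(\Gamma\cap N)$ spans a lattice in $\fn$ \cite[Chapters II and III]{Rag}. So for $\gamma\in\Gamma$ the characteristic polynomial of $\Ad\gamma$ on $\fn$ has integer coefficients. The action on $\fg/\fn$ is trivial.

Let $w$ be the homomorphism on $G$ whose coordinates are the weights. A bound on $w(\gamma)$ leaves finitely many possible characteristic polynomials. Hence $w(\Gamma)$ is discrete. It is cocompact in $w(G)$, so it is free abelian of rank $r(G)$.

For the same reason the characters $e^\chi$, for $\chi$ a root, take finitely many values on $K=\Gamma\cap\ker w$. Their common kernel $K_0$ in $\Gamma$ therefore has finite index in $K$. It acts unipotently on $\fg$, so it is a nilpotent normal subgroup and $K_0\subset\Fit(\Gamma)$. On the other hand $\Fit(\Gamma)$ is nilpotent and contains $\Gamma\cap N$. So it acts unipotently on $\fn$, and $\Fit(\Gamma)\subset K$. The lemma follows.
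\end{proof}

\begin{Cor}\label{PolyCor}
Let $\Gamma$ and $\Lambda$ be polycyclic groups, and let $r$ and $r'$ be the Hirsch lengths of $\Gamma/\Fit(\Gamma)$ and $\Lambda/\Fit(\Lambda)$.
\begin{enumerate}
\item If there is a regular map $\Gamma\to\Lambda\times Y$, then $r\le r'$.
\item If there is a regular map $F_2^n\to\Lambda\times Y$, then $n\le r'$. In particular $F_2\times F_2$ does not coarsely embed in any group $\ZZ^m\rtimes\ZZ$.
\item If $r\ge1$ and there is a regular map $\Gamma\to X\times Y$, where $X$ is a symmetric space of noncompact type, then $\rank X\ge r+1$.
\end{enumerate}
\end{Cor}
\begin{proof}
For (1) and (2) combine Lemma \ref{Fitting} with Theorem \ref{Main} and Corollary \ref{Trees}.

In (3), take a model of $\Gamma$ that has a lattice. It is unimodular, so its nonzero weights $\alpha_i$, listed with multiplicity, add up to zero. Let $\beta_i\circ\lambda=c_i\alpha_i$ as in Theorem \ref{Main}. The form $\sum\beta_i/c_i$ is a positive combination of positive roots, so it is not zero. It vanishes on the image of $\lambda$, which has dimension at least $r$.
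\end{proof}

For a number field $K$ with ring of integers $\mathcal O_K$, put $\Gamma_K=\mathcal O_K\rtimes\mathcal O_K^\times$. Let $n_K$ be the degree of $K$ and $p_K$ its number of archimedean places. The group $\Gamma_K$ has exponential growth exactly when $p_K\ge2$.

\begin{Cor}\label{Fields}
Let $K$ and $K'$ be number fields with $p_K,p_{K'}\ge2$. The following are equivalent:
\begin{enumerate}
\item there is a regular map $\Gamma_K\to\Gamma_{K'}$;
\item there is a regular map $\Gamma_K\to\Gamma_{K'}\times Y$ for some $Y$ of subexponential growth;
\item $n_K\le n_{K'}$ and $p_K\le p_{K'}$.
\end{enumerate}
\end{Cor}
\begin{proof}
Put $d_v=1$ for a real place $v$ and $d_v=2$ for a complex one. By Dirichlet's unit theorem $\Gamma_K$ is a cocompact lattice in the semidirect product of $K\otimes\RR$ with its group of elements of norm $\pm1$. The latter product has the closed cocompact subgroup
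$$G_K=\Bigl(\bigoplus_v\RR^{d_v}\Bigr)\rtimes\Bigl\{(t_v):\ \sum_v d_vt_v=0\Bigr\},$$
a diagonal group with weight $t_v$ on $\RR^{d_v}$. Hence $e(\Gamma_K)=n_K$ and $r(\Gamma_K)=p_K-1$, and (2) implies (3) by Theorem \ref{Main}. Clearly (1) implies (2).

Assume (3). We assign disjoint sets of places of $K'$ to the places of $K$. If $K'$ has at least as many complex places as $K$, give each complex place of $K$ a complex place, and each real place any one of those left. This is possible as $p_K\le p_{K'}$. Otherwise use all the complex places of $K'$ for complex places of $K$, give two real places to each remaining complex place, and give one real place to each real place. This is possible as $n_K\le n_{K'}$.

Extending the Hilbert curve by self-similarity to both half-lines gives a map $\varphi:\RR\to\RR^2$ with two properties. First, $\|\varphi(x)-\varphi(x')\|\le C|x-x'|^{1/2}$. Second, for every $\rho>0$ the preimage of a disc of radius $\rho$ is covered by $C$ intervals of length $\rho^2$.

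Define $G_K\to G_{K'}$ as follows. If a real place $v$ received a complex place $w$, put $x_w=\varphi(x_v)$ and $t_w=t_v/2$. For every other $v$, copy the coordinates of $x_v$ to the places $w$ that it received, and put $t_w=t_v$. At unused places put $x_w=0$ and $t_w=0$. Then $\sum d_wt_w=\sum d_vt_v=0$, so the map is well defined. It is regular by \eqref{Bounded} and the two properties of $\varphi$.
\end{proof}

\begin{ex}
The Hirsch length of $\Gamma_K$ is $n_K+p_K-1$, and it detects neither inequality of Corollary \ref{Fields}. Let $K_1$ be a totally real quartic field, $K_2$ a totally complex sextic field and $K_3$ a totally real quintic field. The Hirsch lengths are $7$, $8$ and $9$, and the three groups have the same growth type and the same Poincar\'e profiles \cite{HMT}. There is no regular map $\Gamma_{K_1}\to\Gamma_{K_2}$, because the rank would drop from $3$ to $2$. There is none $\Gamma_{K_2}\to\Gamma_{K_3}$, because the dimension of the exponential radical would drop from $6$ to $5$.
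\end{ex}

\end{document}
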